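\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Qb{\overline{\mathbb Q}}
\def\Hy{\mathbb H}
\def\E{\mathbb E}
\def\cS{\mathcal S}
\def\cP{\mathcal P}
\def\cO{\mathcal O}
\def\cG{\mathcal G}
\def\cC{\mathcal C}
\def\vol{\mathrm{vol}}
\def\dist{\mathrm{dist}}
\def\tr{\mathrm{tr}}
\def\SO{\mathrm{SO}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Polynomial finiteness of hyperplanes]{Polynomial finiteness of hyperplanes in non-arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E40; Secondary 37A17, 11G50}

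\begin{document}

\begin{abstract}
We prove that, for $n\ge4$, the total volume of the totally geodesic hyperplanes of any non-arithmetic hyperbolic $n$-manifold of finite volume is bounded by a power of the volume of the manifold. The exponent depends only on $n$. This is a quantitative form of the finiteness theorem of Bader--Fisher--Miller--Stover. Earlier bounds, due to Lindenstrauss--Mohammadi and Ohm--Sanchez, concern hybrid manifolds and have exponents that depend on the spectral gap. The proof uses equidistribution of intersections of hyperplanes, heights, and a rigidity argument of Beckman--Quarles type for Galois conjugates of angles.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{hyperplane} of a hyperbolic manifold we mean an immersed totally geodesic hypersurface of finite volume. An arithmetic manifold with one hyperplane has infinitely many, and Reid and McMullen asked whether a non-arithmetic manifold can have infinitely many. Fisher--Lafont--Miller--Stover \cite{FLMS} proved finiteness for a class containing the hybrids of Gromov--Piatetski-Shapiro \cite{GPS}. Finiteness in general is due to Bader--Fisher--Miller--Stover \cite{BFMS}, and for closed $3$-manifolds also to Margulis--Mohammadi \cite{MM}. Both general proofs take a limit along an infinite sequence of hyperplanes of one manifold, and so they give no bound.

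For hybrids, bounds were found by Lindenstrauss--Mohammadi \cite{LM} when $n=3$ and by Ohm--Sanchez \cite{OS} when $n\ge3$. They rest on the angle rigidity theorem of \cite{FLMS}, which needs the gluing hypersurface, and their exponents deteriorate with the spectral gap. Our main result needs neither a gluing nor a gap.

\begin{thm}\label{thm:main}
For every $n\ge4$ there is $A=A(n)$ such that every non-arithmetic hyperbolic $n$-manifold $M$ of finite volume satisfies
$$\sum_{S\text{ a hyperplane of }M}\vol_{n-1}(S)\ \le\ \bigl(2+\vol_n(M)\bigr)^{A}.$$
\end{thm}

By the Margulis lemma the volume of a hyperplane is bounded below in terms of $n$. Hence $M$ has $O_n(\vol(M)^A)$ hyperplanes. The theorem is also a criterion for arithmeticity: one hyperplane of volume greater than $(2+\vol M)^A$ forces $M$ to be arithmetic. Finite covers of a hybrid show that $A$ cannot be smaller than $1$. We argue by contradiction along a sequence of manifolds and do not compute $A(n)$. We do not treat $n=3$ or submanifolds of higher codimension.

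In related work, Belolipetsky--Bogachev--Kolpakov--Slavich \cite{BBKS} bound linearly in the volume the number of subspaces fixed by finite subgroups of the commensurator. Hu--Zhang \cite{HZ} recently used Hodge theory to obtain a linear bound for maximal complex totally geodesic submanifolds of non-arithmetic ball quotients.

\textbf{Overview of the proof.} As in \cite{BFMS,MM}, we study the lattice $\Gamma$ of $M$ at every place $\sigma$ of its trace field. Suppose that the hyperplanes have very large volume.

Step 1: The hyperplanes equidistribute with a polynomial rate that does not involve the spectral gap. Moreover, any $\Gamma$-invariant property of a pair of crossing hyperplanes holds with a frequency that depends only on their angle (Proposition \ref{prop:pairs}). The passage from transversal dimension to extra invariance is in the spirit of \cite{Ve,EMV,LM,OS}. For effective equidistribution of hyperplanes and of intersection points in a fixed manifold, see Torkaman--Zhang \cite{TZ}.

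Step 2: Suppose that some element of $\Gamma$ is large at $\sigma$. Then on certain small sets of hyperplanes the $\sigma$-conjugate of the normal vector is almost constant. This is a finite version of the circle-preserving property in \cite{MM}. By Step 1, there is an angle whose conjugate is almost always the same. An argument modelled on the Beckman--Quarles theorem \cite{BQ} (see \cite{Ty} for other fields) shows that all angles are almost preserved. So $\sigma$ is close to the identity place (Proposition \ref{prop:fast}).

Step 3: If elements of moderate length grow subexponentially at $\sigma$, then exponentially long words hardly grow at all (Proposition \ref{prop:slow}).

Step 4: Step 2 and the height gap theorem of Breuillard \cite{Br} bound the degree of the trace field and the heights of short loops. It follows that Step 3 applies at every place other than the identity. If $M$ has cusps, this gives arithmeticity directly. If $M$ is closed, it produces an element of the commensurator with tiny translation length, and we conclude with the criterion of Margulis.

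\section{Preliminaries}

\textbf{Standing hypothesis and asymptotic notation.} Fix $n\ge4$ and suppose that Theorem \ref{thm:main} fails. Passing to orientation covers, we get a sequence of non-arithmetic manifolds $M=\Gamma\backslash\Hy^n$, with $\Gamma<G=\SO^\circ(n,1)$, and finite unions $\Sigma$ of hyperplanes, such that
$$T:=\log\vol(\Sigma)\quad\text{satisfies}\quad \log(2+\vol M)=o(T).$$
We suppress the index, and take all limits along a fixed non-principal ultrafilter. Every object below may depend on the index. For this reason estimates are automatically uniform in base points, places and similar data. The constants $\kappa>0$ (small), $C$ (large) and those implicit in $\ll$ and $O(\cdot)$ depend only on $n$, and may change from line to line.

Choose $R$ with
$$\log(2+\vol M)+\log T=o(R),\qquad R=o(T).$$
Let $m\le\log R$ be an integer tending to infinity, and put
$$t=m^{-1/8}\,T.$$
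Finitely many quantities $C(m)$, depending only on $m$ and $n$, will appear. We let $m$ grow so slowly that $C(m)R=o(t)$ for all of them.

\textbf{Hyperplanes.} Let $V=\R^{n+1}$ with the standard form $\ip{\cdot}{\cdot}$ of signature $(n,1)$, and let $\cS=\{w:\ip ww=1\}$. A vector $w\in\cS$ is a unit normal to a hyperplane of $\Hy^n$. Two hyperplanes cross when $|\ip w{w'}|<1$, and $G$ is transitive on the pairs with a given $\ip w{w'}\in(-1,1)$. Fix $e\in\cS$, with stabilizer $H\simeq\SO^\circ(n-1,1)$. Let $X=\Gamma\backslash G$, and let $\cP\subset\cS$ be the set of all unit normals to lifts of $\Sigma$.

\textbf{Thick-thin decomposition.} From each cusp remove the horoball on whose boundary the shortest translation has a fixed small length. What remains is the \emph{core}. The \emph{depth} of a point of $M$, $\Hy^n$, $X$ or $G$ is its distance from the core or its preimage. Since $n\ge4$, the estimate of Reznikov \cite{Re} for the volume of Margulis tubes shows that closed geodesics have length at least $(2+\vol M)^{-C}$. So the injectivity radius on the core is at least $e^{-o(R)}$.

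The preimage of the core in $\Hy^n$ is connected. We fix a $\Gamma$-invariant $1$-dense subset $\cO$ of it, with $e^{o(R)}$ orbits. When $o\in\cO$ is understood we write $|\gamma|=\dist(o,\gamma o)$, and call $\gamma\in\Gamma$ a \emph{loop at $o$ of length $|\gamma|$}.

Let $\mathcal N(x)$ be the number of $v\in\cP$ whose hyperplane passes within a fixed distance of $x$. On the core, comparison of volumes gives $\mathcal N\le e^{T+o(R)}$. At depth $r$ we have
\begin{equation}\label{eq:N}
\mathcal N\le e^{T+o(R)+r}.
\end{equation}
Indeed, use the upper half-space in which the horoball is $\{x_n>1\}$ and $x=(0,e^r)$. Every hyperplane counted meets the layer $\{\frac12\le x_n\le1,\ \|x'\|\le Ce^r\}$ in volume $\gg e^{(n-2)r}$, and this layer is covered by $O(e^{(n-1)r})$ unit balls centred in the core. The part of $M$ of depth at least $r$ has volume at most $\vol(M)e^{-(n-1)r}$. Hence
\begin{equation}\label{eq:cusp}
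\int_{\mathrm{depth}\ge r}(e^{-T}\mathcal N)^j\ \le\ e^{o(R)-(n-1-j)r}\qquad(j=0,1,2).
\end{equation}

\section{Equidistribution of hyperplanes and of their intersections}

Fix a large $l=l(n)$ and a compact neighbourhood $\Omega$ of $e$ in $\cS$.

\begin{prop}\label{prop:equi}
There is $\mathfrak d=e^{T+o(R)}$ such that, for all $g\in G$ of depth at most $\kappa T$ and all $\varphi\in C_c^\infty(\Omega)$,
$$\sum_{v\in\cP}\varphi(g^{-1}v)=\mathfrak d\Bigl(\int\varphi+O\bigl(e^{-\kappa T}\|\varphi\|_{C^l}\bigr)\Bigr).$$
\end{prop}

A \emph{cell} is a smooth probability density $\varphi$ on $\cS$ such that, for some $g$ of depth $o(T)$, the function $\varphi(g\,\cdot)$ is supported on vectors of norm $e^{o(T)}$ and has $C^l$-norm $e^{o(T)}$. Cells considered together are understood to admit the same $g$. A \emph{sample} from $\varphi$ is a random $v\in\cP$, chosen with probability proportional to $\varphi(v)$. Different samples are always independent. Proposition \ref{prop:equi} applies to cells by a partition of unity.

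\begin{prop}\label{prop:pairs}
For every $\Gamma$-invariant $\Phi:\cP\times\cP\to[0,1]$ there is $F_\Phi:\R\to[0,1]$ with the following property. Let $v,v'$ be samples from cells $\varphi,\varphi'$. Let $\theta=e^{-o(T)}$, and let $p$ be the $\varphi\times\varphi'$-measure of $\{|\ip w{w'}|\ge1-\theta\}$. Then
$$\E\,\Phi(v,v')=\iint F_\Phi(\ip w{w'})\,\varphi(w)\varphi'(w')\,dw\,dw'+O(e^{-\kappa T}+p).$$
\end{prop}

In particular, moving both cells by the same element of $G$ hardly changes $\E\,\Phi$, as long as they remain cells. Both propositions come from the next lemma. Let $\{a_s\}$ be the frame flow and $N^\pm\simeq\R^{n-1}$ its horospherical subgroups. Let $\phi_\rho$ be a smooth approximate identity on $G$ at scale $\rho$.

\begin{lem}\label{lem:invariance}
Let $j\in\{1,2\}$, let $\alpha\in(0,1/2]$ depend only on $n$, and let $\rho=e^{-\alpha T}$. Let $\beta$ be a measure on $X$, invariant under $\{a_s\}$ and under subgroups $U^\pm\simeq\R^j$ of $N^\pm$. Suppose that
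$$\beta(\mathrm{depth}\ge r)\le e^{o(T)-r}\ \ (r\ge0),\qquad \|\beta*\phi_\rho\|_{L^2(\mathrm{depth}\le\alpha T)}\le e^{o(T)}\rho^{\alpha-j/2}.$$
Let $\tilde\beta$ be the lift of $\beta$ to $G$, and let $\phi$ be a fixed translate of $\phi_1$ over the core. Then
$$\tilde\beta(f)=\tilde\beta(\phi)\int f+O\bigl(e^{-\kappa T}\|f\|_{C^l}\bigr)$$
for every smooth $f$ supported in a unit ball of $G$ of depth at most $\kappa T$.
\end{lem}

\begin{proof}
Let $f$ be a function on $X$ with $\|f\|_{C^2}\le1$, and let $Z\in\mathrm{Lie}(N^+)$. Consider the function $z\mapsto\ip{f(\cdot\,n_z)}{f}_{L^2}$ on $N^+$. The centralizer of $\{a_s\}$ acts on $N^+$ by dilations and rotations. Derivatives along this action can be transferred to $f$, so those of order at most two are bounded by $e^{o(T)}$. The corresponding vector fields span the tangent space at $z$ at scale $|z|$. Therefore
$$|\ip{Zf(\cdot\,n_z)}{Zf}_{L^2}|\le e^{o(T)}(1+|z|)^{-2}.$$
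Normalize so that $a_s^{-1}n_za_s=n_{e^sz}$, and choose $s$ with $e^{-s}=\rho^{1-\alpha/2}$. Let $\bar f(x)$ be the average of $Zf(xua_s)$ over the unit ball of $U^+$. Then $\beta(Zf)=\beta(\bar f)$. The function $\bar f$ is bounded and $O(e^s)$-Lipschitz, and $\|\bar f\|_2\le e^{o(T)}e^{-js/2}$. Replacing $\beta$ by $\beta*\phi_\rho$ gives
$$|\beta(Zf)|\le e^{o(T)}\bigl(\rho^{\alpha-j/2}e^{-js/2}+\rho e^s+e^{-\alpha T}\bigr)\le e^{-\kappa T}.$$
The same holds for $N^-$. Taking brackets, $|\beta(Zf)|\le e^{-\kappa T}\|f\|_{C^3}$ for all $Z$ in a basis of $\mathrm{Lie}(G)$.

A function of integral zero on a bounded ball of $G$ is a sum $\sum Z_if_i$, with $f_i$ of bounded support and controlled $C^3$-norm. Periodizing at depth $r$ costs a factor $e^{o(T)+(n-1)r}$. So $\tilde\beta$ almost annihilates such functions at depth at most $\kappa T$. It remains to join the support of the given function to that of $\phi$, in $X$, by a chain of $e^{o(T)}$ balls.
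\end{proof}

Let $\Lambda$ be the $G$-invariant measure on $\cS\times\cS$ obtained by integrating $e^{-2T}\sum_{v,v'\in\cP}\delta_{(g^{-1}v,g^{-1}v')}$ over $\Gamma g\in X$. Let $\mathrm{Cl}(\rho)$ be the measure of the pairs in $\Omega^2$ at Euclidean distance at most $\rho$.

\begin{lem}\label{lem:dimension}
For $e^{-\kappa T}\le\rho\le1$ we have $\mathrm{Cl}(\rho)\le e^{o(T)}\rho^{\,n-2+\kappa}$.
\end{lem}

\begin{proof}
Call a pair $\delta$-tangent if $|\ip w{w'}-1|\le\delta$, and let $\mathrm{Tan}(\delta)$ be the measure of such pairs in $\Omega^2$. The diagonal of $\Omega^2$ has measure $O(e^{-T})$. Off the diagonal, the conditional measure of $\Lambda$ given $w=e$ is $H$-invariant. Projection to $e^\perp$ identifies the $H$-orbits near $e$ with components of the quadrics $\ip yy=q$, $y\ne0$. For the invariant measure $dy/dq$, the ball of radius $\rho$ has mass $O(\rho^{n-2})$, and has mass zero unless $|q|\le\rho^2$. A fixed small ball has mass $\gg1$ when $q$ is small. Thus
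\begin{equation}\label{eq:cl}
\mathrm{Cl}(\rho)\ll\rho^{n-2}\,\mathrm{Tan}(\rho^2)+e^{-T}.
\end{equation}
By \eqref{eq:cusp} this already gives $\mathrm{Cl}(\rho)\le e^{o(T)}\rho^{n-2}$. We improve it by counting tangencies as in the K\H ov\'ari--S\'os--Tur\'an theorem.

For $x=\Gamma g$ let $\nu_x$ be $e^{-T}$ times the counting measure on $g^{-1}\cP\cap\Omega$. Let $b_x(\eta)$ be the largest $\nu_x$-mass of the $\eta$-neighbourhood of an affine subspace of $V$ of dimension $n-2$. Since $n-2\ge2$ and $V$ has no isotropic plane, the restriction of $\ip ww-1$ to such a subspace has quadratic part of size $\gg1$. So the part of $\Omega$ in the neighbourhood is covered by $O(\eta^{-(n-2)+1/2})$ balls of radius $\eta$. By Cauchy--Schwarz,
$$\int_Xb_x(\eta)^2\,dx\ll\eta^{-(n-2)+1/2}\,\mathrm{Cl}(2\eta)\le e^{o(T)}\eta^{1/2}.$$
Let $p_x$ be the $\nu_x^2$-mass of the $\eta^3$-tangent pairs. By H\"older's inequality, the quadruples $(w,w_1,w_2,w_3)$ in which $w$ is $\eta^3$-tangent to each $w_i$ have mass at least $p_x^3/|\nu_x|^2$. In such a quadruple, either some $w_i$ is within $\eta$ of the span of the previous ones, or $w$ is within $O(\eta)$ of the affine subspace $\{y:\ip y{w_i}=1,\ i=1,2,3\}$, which has dimension $n-2$. Hence $p_x^3\ll|\nu_x|^5b_x(C\eta)$. By \eqref{eq:N} and \eqref{eq:cusp},
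$$\mathrm{Tan}(\eta^3)\le e^{o(T)}\bigl(e^{2r}\eta^{1/12}+e^{-r}\bigr)\qquad\text{for all }r\ge0.$$
Take $e^{-r}=\eta^{1/36}$ and substitute in \eqref{eq:cl}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equi}]
Let $\beta$ be $e^{-T}$ times the volume on the union of closed $H$-orbits $\{\Gamma g:ge\in\cP\}$. Then
$$\beta*\phi_\rho(\Gamma g)\ll e^{-T}\rho^{-n}\,\#\{v\in\cP:\|g^{-1}v-e\|\le C\rho\}.$$
Hence $\|\beta*\phi_\rho\|_2^2\ll\rho^{-n}\mathrm{Cl}(C\rho)\le e^{o(T)}\rho^{-2+\kappa}$. Since $H\supset\SO^\circ(3,1)$, Lemma \ref{lem:invariance} applies with $j=2$. The total mass of $\beta$ is comparable to $1$, and by \eqref{eq:cusp} most of it lies at depth at most $R$. So $\tilde\beta(\phi)=e^{o(R)}$. The proposition follows by lifting $\varphi$ from $G/H$ to $G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pairs}]
Fix $e'\in\cS$ orthogonal to $e$, and put $e_c=ce+\sqrt{1-c^2}\,e'$. The stabilizer of $(e,e_c)$ is a group $L\simeq\SO^\circ(n-2,1)$ independent of $c\in(-1,1)$. A pair $(v,v')$ with $\ip v{v'}=c$ determines the coset $\{g:ge=v,\ ge_c=v'\}$ of $L$. For an interval $J\subset(-1,1)$, sum the Haar measures on these cosets over all pairs in $\cP^2$ with $c\in J$, with weights $e^{-2T}\Phi(v,v')$. This is the lift of an $L$-invariant measure $\beta_{J,\Phi}$ on $X$.

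The first hypothesis of Lemma \ref{lem:invariance} follows from \eqref{eq:cusp}. The curve $c\mapsto(e,e_c)$ is covered by $O(\rho^{-1})$ products of two $\rho$-balls, and $\dim G/L=2n-1$. So, if $\alpha$ is small, Proposition \ref{prop:equi} gives
$$\beta_{J,\Phi}*\phi_\rho\le e^{o(T)}\rho^{-(2n-1)}\rho^{-1}\rho^{2n}=e^{o(T)}$$
at depth at most $\alpha T$. Since $L\supset\SO^\circ(2,1)$, Lemma \ref{lem:invariance} applies with $j=1$, uniformly in $J$ and $\Phi$.

Divide $(-1,1)$ into intervals $J$ of length about $e^{-\kappa'T}$, where $\kappa'$ is much smaller than the exponents obtained so far. On $J$ put $F_\Phi=\tilde\beta_{J,\Phi}(\phi)/\tilde\beta_{J,1}(\phi)$, and put $F_\Phi=0$ where this is undefined. At the cost $O(p+e^{-\kappa T})$, cut off $\varphi\times\varphi'$ smoothly to $|c|\le1-\theta/2$. In the coordinates $G/L\times(-1,1)$ its derivatives are then $e^{o(T)}$, so on each $J$ we may freeze $c$. Applying the lemma to $\beta_{J,\Phi}$ and $\beta_{J,1}$ and summing over $J$ gives
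$$\E\,\Phi(v,v')=\E\,F_\Phi(\ip v{v'})+O(e^{-\kappa T}+p).$$
Proposition \ref{prop:equi} evaluates the right-hand side.
\end{proof}

For $x\in\Hy^n$ of depth $o(T)$, let $\psi_x$ be the cell proportional to $\chi(e^{R/10}\ip wx)$, where $\chi\ge0$ is a fixed even bump function supported in $[-1/2,1/2]$. It is supported on hyperplanes within $e^{-R/10}$ of $x$. If the hyperplane of $w$ is within $e^{-R/10}$ of $x$, then the law of $\ip w\cdot$ under $\psi_x$ is within $e^{-\kappa R}$, in total variation, of the law of a coordinate on $S^{n-1}$. So for each $\Phi$ there is a number $\bar\Phi$ such that
\begin{equation}\label{eq:through}
\E\,\Phi(v,v')=\bar\Phi+O(e^{-\kappa R})
\end{equation}
whenever $v'$ is sampled from $\psi_x$ and $v$ from any cell of hyperplanes within $e^{-R/10}$ of $x$. The number $\bar\Phi$ depends neither on $x$ nor on that cell.

\section{Short loops and heights}

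\begin{lem}\label{lem:loops}
Let $j\in\{n-1,n\}$, and let $\Delta$ be a torsion-free lattice of $\Hy^j$ of covolume at most $e^{b}$, $b\ge1$. Let $o$ be a point of injectivity radius at least $e^{-o(R)}$, and let $R\le\ell\ll T$. Suppose that $Y\subset B(o,\ell/2)$ has at least half of the volume of this ball, and put $\cG=\{\gamma\in\Delta:\gamma Y\cap Y\ne\emptyset\}$. Then
$$\#\cG\ge e^{(j-1)\ell-2b-o(R)}.$$
If moreover $\ell\ge Cb$, then the only quadratic forms on $\R^{j+1}$ preserved by $\cG$ are the multiples of the Lorentz form.
\end{lem}

\begin{proof}
By Cauchy--Schwarz on $\Delta\backslash\Hy^j$ we have $\sum_\gamma\vol(Y\cap\gamma Y)\ge e^{-b}\vol(Y)^2\gg e^{(j-1)\ell-b}$. Also $\vol(Y\cap\gamma Y)\ll e^{(j-1)(\ell-|\gamma|)/2}$, and a unit ball contains $e^{o(R)}$ orbit points. So $\sum_\gamma\vol(Y\cap\gamma Y)^2\le e^{(j-1)\ell+o(R)}$. A second use of Cauchy--Schwarz gives the first claim.

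Let $Q$ be another invariant form. Subtracting a multiple of the Lorentz form and scaling, we may assume that $Q(o)=0$ and that $Q$ has sup norm $1$ on the visual sphere at $o$. As $Q(\gamma o)=0$, the direction $\gamma^+$ of $\gamma o$ satisfies $|Q(\gamma^+)|\ll e^{-|\gamma|}$ for $\gamma\in\cG$. By the Remez inequality, $\{|Q|\le\varepsilon\}$ has measure $O(\varepsilon^\kappa)$. Packing then gives $\#\cG\le e^{(j-1-\kappa)\ell+o(R)}$, a contradiction.
\end{proof}

Let $o\in\cO$. Most geodesics of length $O(T)$ from $o$ stay at depth at most $R$. To see this, thicken the sphere of directions at $o$ along weak stable leaves, and use \eqref{eq:cusp}, the invariance of the Liouville measure, and $\log T=o(R)$. So the lemma applies to $\Gamma$, with $Y$ the set of points of $B(o,\ell/2)$ joined to $o$ by a geodesic of depth at most $R$. Denote the resulting symmetric set by $\cG_\ell(o)$. It has $e^{(n-1)\ell+o(R)}$ elements. Let $\gamma$ be uniformly random in $\cG_\ell(o)$, and let $Q$ be a polynomial of degree at most two with sup norm $1$ on the visual sphere. The same packing argument gives
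\begin{equation}\label{eq:spread}
\mathbb P(|\gamma|\le\ell-r)\le e^{o(R)-r},\qquad \mathbb P(|Q(\gamma^+)|\le\varepsilon)\le e^{o(R)}(\varepsilon+e^{-\ell/2})^\kappa .
\end{equation}

A discrete subgroup of $G$ which is not Zariski dense preserves a point, a horosphere or a proper totally geodesic subspace, and therefore a second quadratic form. So $\cG_R(o)$ generates a Zariski dense subgroup. In any linear representation, the spans of the words of length at most $1,2,\dots$ increase strictly until they stabilize. Hence, for each $q$, there is a set $B_q(o)$ of words of length at most $C(q)$ in $\cG_R(o)$ such that evaluation on $B_q(o)$ is an isomorphism on the polynomial functions of degree at most $q$ on $\SO(V)$.

\textbf{Places and the trace field.} By local rigidity \cite{We,GR} we may assume that $\Gamma$ has algebraic entries. Then so do the vectors of $\cP$. By a \emph{place} $\sigma$ we mean an embedding of $\Qb$ in $\C$ or in some $\C_p$. Places carry the usual measure, which has mass one above each place of $\Q$. We use Euclidean norms at archimedean places, sup norms at finite places, and the associated operator norms. The height of a number, vector or matrix is $h(x)=\int\log^+\|x\|_\sigma\,d\sigma$.

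Consider the $\tau\in\mathrm{Gal}(\Qb/\Q)$ for which there is $c\in\mathrm O(V_{\Qb})$ with $\tau(\gamma)=\pm c\gamma c^{-1}$ for all $\gamma\in\Gamma$. They form an open subgroup. Let $\Bbbk\subset\R$ be its fixed field, and let $d=[\Bbbk:\Q]$. A place is \emph{standard} if it restricts to the inclusion $\Bbbk\subset\R$. The standard places have measure $1/d$. Let $d_\sigma$ be the local degree of $\Bbbk$ if $\sigma$ is finite, and $1$ otherwise. If $x$ has bounded degree over $\Bbbk$, then
\begin{equation}\label{eq:liouville}
d_\sigma\log^+\|x\|_\sigma\ll d\,h(x)\qquad\text{for every }\sigma.
\end{equation}

Fix a large $C_0=C_0(n)$. Let $h_0$ be the largest height of an eigenvalue of a loop of length at most $C_0R$ at a point of $\cO$. The height gap theorem \cite[Corollary 1.7]{Br} states that, if a finite subset of $\mathrm{GL}_{n+1}(\Qb)$ contains $1$ and generates a group that is not virtually solvable, then some word of length at most $C$ in it has an eigenvalue of height at least $\kappa$. Applied to $\cG_R(o)$, it gives
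\begin{equation}\label{eq:gap}
h_0\gg1.
\end{equation}

\begin{lem}\label{lem:coordinates}
There are isometries $\iota_o$, $o\in\cO$, from $V_{\Qb}$ to $\Qb^{n+1}$ with the form $\sum x_i^2$, such that $\iota_{\gamma o}=\iota_o\gamma^{-1}$ and the following hold.
\begin{enumerate}
\item If $\dist(o,o')\le4R$, then $\iota_o\iota_{o'}^{-1}$ has height $O(h_0)$ and bounded degree over $\Bbbk$.
\item There is a field $E_o$ of bounded degree over $\Bbbk$ such that, in the coordinates $\iota_o$, all elements of $\Gamma$ and of $\cP$ are fixed up to sign by $\mathrm{Gal}(\Qb/E_o)$.
\item If $o$ and $\gamma o$ are joined by a path of depth at most $R$ and length at most $\ell$, $\ell\ge R$, then $h(\iota_o\gamma\iota_o^{-1})\ll h_0\ell/R$.
\end{enumerate}
\end{lem}

\begin{proof}
We use a standard fact. For a fixed morphism of affine $\Q$-varieties, each algebraic point $y$ of the image has a preimage of height $O(1+h(y))$ and of bounded degree over $\Q(y)$. (Stratify the image so that each stratum has a finite multisection.)

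Among the squares of the elements of $B_2(o)$ choose a basis $\mathcal B_o$ of $\mathrm{End}(V)$, equivariantly in $o$. The traces of the words of length at most three in $\mathcal B_o$ lie in $\Bbbk$ and have height $O(h_0)$. They determine the structure constants of this basis, and so they determine the tuple $\mathcal B_o$ up to isometry. By the fact above, there is $\iota_o$ in which $\mathcal B_o$ has height $O(h_0)$ and entries in a field $E_o$ of bounded degree over $\Bbbk$.

If $\dist(o,o')\le4R$, the matrix of $b'\in\mathcal B_{o'}$ in the coordinates $\iota_o$ is determined by the traces $\tr(bb')$, $b\in\mathcal B_o$. So it has height $O(h_0)$ when $C_0$ is large. The matrices of $\mathcal B_{o'}$ in the two coordinate systems determine $\iota_o\iota_{o'}^{-1}$ up to sign, and (1) follows. We get (3) by multiplying $O(\ell/R)$ such transition matrices.

An element of $\mathrm{Gal}(\Qb/E_o)$ acts on $\iota_o\Gamma\iota_o^{-1}$ by a conjugation, up to a sign character. The conjugation fixes the basis of squares, so it is trivial. By Borel density, $\pm v\in\cP$ are the only unit vectors fixed by all squares in the stabilizer of $v$. This proves (2).
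\end{proof}

\begin{lem}\label{lem:normal}
With probability $1-o(1)$, a sample $v$ from $\psi_o$ satisfies $h(\iota_ov)\ll h_0T/R$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:equi}, no vector has probability more than $e^{-T+R/10+o(R)}$. By \eqref{eq:cusp}, the part of $\Sigma$ of depth at least $R-C$ has volume at most $e^{T-2R+o(R)}$. Apply the argument preceding \eqref{eq:spread} to the geodesic flow of $\Sigma$. It shows that, with probability $1-o(1)$, most geodesics of length $CT$ in the hyperplane of $v$, issuing from the point nearest to $o$, stay at depth at most $R$. The stabilizer of $v$ has covolume at most $2e^T$. So Lemma \ref{lem:loops} gives elements of it, represented by paths of length $O(T)$ and depth at most $R$, which have no common fixed vector $y\ne0$ in $v^\perp$; otherwise they would preserve $\ip\cdot y^2$. At most $n$ of them suffice to determine $\pm v$. Now use Lemma \ref{lem:coordinates}(3).
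\end{proof}

\section{Places of fast growth}

\begin{defn}
An archimedean place $\sigma$ is \emph{$\eta$-standard} if there are $\Theta_g\in\mathrm O(V_\C)$, defined up to sign for $g\in G$ of depth at most $t$, such that
$$\Theta_{\gamma g}=\pm\sigma(\gamma)\Theta_g,\qquad \Theta_g^{-1}\Theta_{gy}=\pm y+O(\eta)$$
for all $\gamma\in\Gamma$ and all $y$ in a fixed neighbourhood of the identity in $G$.
\end{defn}

In this section we fix $o\in\cO$, and compute norms at $\sigma$ in the coordinates $\iota_o$.

\begin{prop}\label{prop:fast}
Let $g_0$ be a loop at $o$ of length at most $t$. There is a function $\omega\ge0$ on the set of places, with
$$\int\omega\,d\sigma=o(h_0t/R)\qquad\text{and}\qquad\sup_\sigma d_\sigma\,\omega(\sigma)=o(d\,h_0t/R),$$
such that the following holds. If $D:=\log\|g_0\|_\sigma>\omega(\sigma)$, then $\sigma$ is archimedean, $D\to\infty$, and $\sigma$ is $e^{-\kappa D}$-standard.
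\end{prop}

\subsection{A long word}
Let $N_1=(n+1)^2$ and $B=B_{q_0}(o)\cup B_{q}(o)$, where $q_0=q_0(n)$ is large and $q=m^{N_1}$. Let $\ell=C(m)R$ be much larger than the lengths of the elements of $B$. We claim that there is $f\in\cG_\ell(o)\cG_\ell(o)$ with $|f|\ge1.9\,\ell$ and
\begin{equation}\label{eq:aligned}
\begin{aligned}
\dist(f^{-1}o,\,bfo)&\ge2|f|+|b|-\ell/10 &&(b\in B\cup\{g_0\}),\\
\dist(bfo,\,b'fo)&\ge2|f|-\ell/10&&(b\ne b'\in B).
\end{aligned}
\end{equation}
Take $f=f_1f_2$ with independent uniform $f_i\in\cG_\ell(o)$. By \eqref{eq:spread}, with probability $1-o(1)$ the length is as stated, and the directions of $fo$ and $f^{-1}o$ are within $e^{-\ell/2}$ of the independent directions of $f_1o$ and $f_2^{-1}o$. The first condition asks these directions to avoid caps of radius $e^{-\ell/100}$, the cap for $f_2$ depending on $f_1$. The second asks $f_1^+$ to avoid a small sublevel set of the quadratic map $\xi\mapsto b^{-1}b'\xi\wedge\xi$, whose size is at least $e^{-o(R)}$. By \eqref{eq:spread}, both hold with probability $1-o(1)$.

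Choose $b_1,\dots,b_m\in B$ inductively so that any $N_1$ of the elements
$$W_j=fb_1fb_2\cdots fb_j\qquad(1\le j\le m)$$
are linearly independent in $\mathrm{End}(V)$. This is possible since at each step $b_j$ has to avoid at most $q$ linear hyperplanes. Put $W=W_mf$, and let $x$ be the midpoint of $[o,fo]$. For $\gamma\in B$ put $p(\gamma)=\gamma Wg_0Wo$. This point is within $t+o(t)$ of $o$.

For $\gamma\ne\gamma'$, the words define a broken geodesic from $p(\gamma)$ to $p(\gamma')$. By \eqref{eq:aligned}, the midpoints of its translates of $[o,fo]$ form a polygonal line with sides longer than $\ell$ and angles $\pi-O(e^{-\ell/2})$. Consequently
\begin{equation}\label{eq:passes}
[p(\gamma),p(\gamma')]\text{ passes within }e^{-R}\text{ of }\gamma W_jx\text{ and of }\gamma Wg_0W_jx\quad(1\le j\le m).
\end{equation}

We now define $\omega$. Let $\omega_1(\sigma)$ be the sum of the following terms:
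\begin{itemize}
\item $\log\|b\|_\sigma$ for $b\in B\cup\{f\}$, and $\bigl|\log|j|_\sigma\bigr|$ for the integers $1\le j\le m$;
\item $\log^+|1/z|_\sigma$, where $z$ runs over the determinants of the $N_1$-tuples of distinct $W_j$, and the determinant of evaluation on $B_{q_0}(o)$ in a fixed rational basis.
\end{itemize}
Let $\omega_2(\sigma)$ be the expectation of $\log\|v\|_\sigma$ for a sample $v$ from $\psi_o$, restricted to the event in Lemma \ref{lem:normal}. Put
$$\omega=m^2\omega_1+m^{-1/4}\omega_2.$$
By Lemmas \ref{lem:coordinates} and \ref{lem:normal} and by \eqref{eq:gap}, $\int\omega\le C(m)h_0+Cm^{-1/4}h_0T/R=o(h_0t/R)$. The pointwise bound follows by applying \eqref{eq:liouville} to each term.

From now on assume $D>\omega(\sigma)$, and drop $\sigma$ from the norms. If $\sigma$ is archimedean, then $D\ge m^2\log2$. Call a sequence of numbers \emph{tame} if it is bounded by $e^{o(D)}$, and a \emph{unit} if its inverse is also tame. The tame sequences, modulo the non-units, form an algebraically closed field, the \emph{residue field}. By the choice of $\omega_1$ it has characteristic zero, the elements of $B$ and the $W_j$ and $W$ are tame, and the determinants $z$ are units. In particular, the reduction of $B^{n+3}$ lies in no hypersurface of $\SO_{n+1}^{n+3}$ of degree at most $q_0$. We write $y\approx y'$ for $\|y-y'\|\le e^{-\kappa D}$.

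\subsection{A linear algebra lemma}
The matrix $(Wg_0)^{-1}$ has norm $e^{(1+o(1))D}$. Let $\xi$ be a row of it of largest norm, rescaled to norm one. For $\gamma\in B$ and $y\ne0$ put
$$\Delta_\gamma(y)=\frac1D\log\frac{\|(\gamma Wg_0)^{-1}y\|}{\|y\|}\in[-1-o(1),\,1+o(1)].$$
Then
\begin{equation}\label{eq:row}
|\ip{\gamma\xi}{y}|\le e^{(\Delta_\gamma(y)-1+o(1))D}\,\|y\|.
\end{equation}
For $k=0,1,2,3$ let $I_k=\{1,\dots,n-1,n+k\}$.

\begin{lem}\label{lem:LA}
Fix a non-zero $P\in\mathbb Z[a]$ depending only on $n$. There are distinct $\gamma_1,\dots,\gamma_{n+3}\in B$ and tame vectors $s_0,\dots,s_3$, with $\ip{s_k}{s_k}=1$, such that:
\begin{enumerate}
\item $P(\pm\ip{s_k}{s_{k'}})$ is a unit for $k\ne k'$;
\item $\sum_{i\in I_k}\Delta_{\gamma_i}(y)\ge-o(1)$ for all $y\ne0$;
\item if this sum is less than $1/4$ and $\ip yy=1$, then $y\approx\pm s_k$.
\end{enumerate}
\end{lem}

\begin{proof}
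Bars denote reduction to the residue field. The rows of an orthogonal matrix have square $1$, so $\bar\xi$ is a non-zero isotropic vector. Let $Z$ be the space of reductions of the tame $y$ for which $(Wg_0)^{-1}y$ reduces to zero. It is totally isotropic, so $r=\dim Z\le(n+1)/2$. A generic tuple $(\gamma_i)\in\SO_{n+1}^{n+3}$ has the following properties.
\begin{itemize}
\item[(a)] The $\gamma_i$ are distinct. The $\gamma_i\bar\xi$, $i\in I_k$, span a non-degenerate hyperplane, and the unit normals $\bar s_k$ of these hyperplanes satisfy $P(\pm\ip{\bar s_k}{\bar s_{k'}})\ne0$ for $k\neq k'$.
\item[(b)] A non-zero vector of $\gamma_iZ$ is orthogonal to at most $r-1$ of the $\gamma_j\bar\xi$, $j\ne i$.
\item[(c)] For $i\ne j$, the space $\gamma_iZ\cap\gamma_jZ$ has dimension at most one. If it is a line, then $2r=n+1$, and the line is not orthogonal to $\gamma_{j'}\bar\xi$ for any $j'\ne i,j$.
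\end{itemize}
Indeed, the orbit of $\bar\xi$ consists of all non-zero isotropic vectors, and two generic isotropic subspaces are disjoint unless they are maximal, when they meet in at most a line. The tuples violating (a)--(c) lie in a hypersurface of degree bounded in terms of $n$. So we can take $\gamma_i\in B$. Let $s_k$ be a unit normal to the $\gamma_i\xi$, $i\in I_k$. Then (1) holds.

Let $\|y\|=1$, and let $\Delta_i$ be the limit of $\Delta_{\gamma_i}(y)$ for $i\in I_k$. If $\Delta_i<0$, then $\bar y\in\gamma_iZ$. If $\bar y$ is not orthogonal to $\gamma_i\bar\xi$, then $\Delta_i=1$ by \eqref{eq:row}. If exactly one $\Delta_i$ is negative, then by (b) at least $n-r\ge2$ of them equal $1$. If two are negative, then $n\ge5$ and the other $n-2$ equal $1$, by (c). In both cases $\sum\Delta_i\ge1$. This proves (2). It also shows that in (3) all $\Delta_i$ lie in $[0,1/4]$. By \eqref{eq:row} and (a), the component of $y$ orthogonal to $s_k$ then has norm at most $e^{-D/2}\|y\|$. Together with $\ip yy=1$ this gives $y\approx\pm s_k$.
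\end{proof}

We take for $P$ the product of all non-zero polynomials which are determinants of matrices of size at most $n+2$ with entries in $\{1,a,-a\}$.

\subsection{Cells on which the conjugate normal is constant}
Call $w\in\cS$ \emph{moderate} if its Euclidean norm at $o$ is $e^{O(t)}$. A \emph{sample at $w$} is a sample from a cell supported within $e^{-\sqrt{tT}+O(t)}$ of $w$. We denote its image under $\sigma$ by $w^*$. Statements about a bounded number of samples are understood to hold with probability $1-o(1)$, for every choice of cells. Put $\delta=e^{-3t}$.

Choose a totally geodesic subspace of codimension two through $p(\gamma_1),\dots,p(\gamma_{n-1})$. Let $\mathsf n_k\in\cS$ be normal to a hyperplane containing this subspace and $p(\gamma_{n+k})$. By \eqref{eq:passes} the subspace passes within $o(t)$ of $o$.

\begin{lem}\label{lem:constant}
If $w\in\cS$ is within $\delta$ of $\pm\mathsf n_k$, then $w^*\approx\pm s_k$.
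\end{lem}

\begin{proof}
Put $\varepsilon=1/(\sqrt m\,D)$ and
$$\Phi(v,v')=\min\bigl(1,|\ip v{v'}|_\sigma^{-\varepsilon}\bigr),\qquad\Psi(v)=\|v\|_\sigma^{-\varepsilon}\le1 .$$
The function $\Phi$ is $\Gamma$-invariant, and $\Phi(v,v')\ge\Psi(v)\Psi(v')$. Since $\omega_2\le m^{1/4}D$, Markov's inequality shows that $\Psi$ has mean $1-o(1)$ under $\psi_o$. So $\bar\Phi=1-o(1)$ in \eqref{eq:through}.

Any $N_1$ of the $W_j$ reduce to a basis of the matrix algebra. Hence, for all $y,y'\ne0$, we have $|\ip y{W_jy'}|=\|y\|\|y'\|e^{o(D)}$ with fewer than $N_1$ exceptions $j$. Therefore, for all $\gamma\in\Gamma$ and $v,v'\in\cP$,
\begin{equation}\label{eq:factor}
\frac1m\sum_{j=1}^m\Phi(v,\gamma W_jv')=\Psi(\gamma^{-1}v)\,\Psi(v')+o(m^{-1/2}).
\end{equation}

Let $v$ be a sample at $w$ and $v'$ a sample from $\psi_x$. Let $\gamma$ be $\gamma_i$ or $\gamma_iWg_0$, with $i\in I_k$. Then $\gamma W_jv'$ is a sample from $\psi_{\gamma W_jx}$. By \eqref{eq:passes} and the choice of $\delta$, the hyperplane of $v$ passes within $e^{-R/10}$ of $\gamma W_jx$. So \eqref{eq:through} and \eqref{eq:factor} give
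$$\E\,\Psi(\gamma^{-1}v)\cdot\E\,\Psi(v')=\bar\Phi+o(m^{-1/2}).$$
Both factors must be $1-o(1)$. Comparing the two choices of $\gamma$, and recalling that $\gamma_i$ is tame, we obtain
$$\E\Bigl[\Psi(v)\bigl(e^{-\Delta_{\gamma_i}(v)/\sqrt m}-1\bigr)\Bigr]=o(m^{-1/2}),\qquad\E\,\Psi(v)=1-o(1).$$
Thus $\E\,\Delta_{\gamma_i}(v)=o(1)$ for every $i\in I_k$. By Lemma \ref{lem:LA}(2), the sum of these quantities tends to zero in probability. Now apply Lemma \ref{lem:LA}(3).
\end{proof}

Two of our four hyperplanes meet at an angle at most $\pi/4$. After changing a sign, we have $c_0:=\ip{\mathsf n_k}{\mathsf n_{k'}}\le-1/\sqrt2$ for some $k\ne k'$. Put $a=\ip{s_k}{s_{k'}}$. Since $1-a^2$ is a unit, Lemma \ref{lem:constant} shows that $\mathsf n_k$ is not within $\delta$ of $\pm\mathsf n_{k'}$. So the angle is at least $\delta^2$.

Two moderate pairs with the same product $c$, $|c|\le1-\delta^{100}$, differ by an element of $G$ of norm $e^{O(t)}$. By Proposition \ref{prop:pairs}, a statement about $\ip{w^*}{w'^*}$ that holds for one such pair holds for all. We call this \emph{transfer}. From Lemma \ref{lem:constant} we get, for all moderate $w,w'$,
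\begin{align}
\ip{w^*}{w'^*}&\approx\pm a&&\text{if }|\ip w{w'}-c_0|\le\delta^5,\label{eq:B1}\\
\ip{w^*}{w'^*}&\approx\pm1&&\text{if }\delta^{100}\le1-\ip w{w'}\le\delta^{10}.\label{eq:B2}
\end{align}

\subsection{From one angle to all angles}
Below, $\eta$ denotes $e^{-\kappa D}$, with $\kappa$ changing as usual.

\begin{lem}\label{lem:F}
There is a step function $F$ on $[-1,1]$, with $F(1)\approx1$ and $F(c_0)\approx a^2$, such that
\begin{enumerate}
\item $|\ip{w^*}{w'^*}^2-F(c)|\le\eta\max(1,|F(c)|)$ for moderate $w,w'$ with $c=\ip w{w'}$, $|c|\le1-\delta^{100}$;
\item $|F(c)-F(c')|\le\eta\max(1,|F(c)|)$ if $|c-c'|\le\delta^{20}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $1+(n-2)c_0\le1-\sqrt2$, there are bounded $u_1,\dots,u_{n-1}\in\cS$ with mutual products $c_0$, and they span a space of signature $(n-2,1)$. The set
$$\cC=\{w\in\cS:\ip w{u_i}=c_0\text{ for all }i\}$$
is a Euclidean circle, of bounded radius greater than one. So every $c\in[-1,1]$ is the product of two points of $\cC$.

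By \eqref{eq:B1} and the choice of $P$, the Gram determinant of $u_1^*,\dots,u_{n-1}^*$ is a unit. On their orthogonal plane take coordinates $(y,z)$ in which the bilinear form is $yz'+y'z$. For $w\in\cC$, the vector $w^*$ is described by its products with the $u_i^*$, which are $\approx\pm a$, and by a point $(y,z)$. The number $2yz$ is a ratio of Gram determinants, so it is a unit.

Let $w,w_1\in\cC$ be at angular distance between $\delta^7$ and $\delta^6$. By \eqref{eq:B2} we may choose the sign of $w_1^*$ so that $\ip{w^*}{w_1^*}\approx1$. We claim that
\begin{equation}\label{eq:same}
\ip{w^*}{u_i^*}\approx\ip{w_1^*}{u_i^*}\ \text{ for all }i,\qquad y_1/y\approx1,\qquad z_1/z\approx1.
\end{equation}
Choose $u_n\in\cC$ with $\ip{u_n}w=c_0$. Then \eqref{eq:B1} applies to $(u_n,w_1)$ as well. The Gram determinant of the $n+2$ vectors $u_1^*,\dots,u_n^*,w^*,w_1^*$ vanishes. Write $\ip{w_1^*-w^*}{u_i^*}\approx\epsilon_ia$ with $\epsilon_i\in\{0,\pm2\}$. The determinant is then approximately the value at $a$ of a polynomial of the form $-a^2\sum\epsilon_i^2+O(a^3)$. By the choice of $P$ this polynomial is zero, so all $\epsilon_i$ vanish. It follows that $2yz\approx2y_1z_1\approx yz_1+y_1z$. Dividing by the unit $yz$, we see that the two ratios in \eqref{eq:same} have product $\approx1$ and sum $\approx2$. This proves the claim.

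By comparison with a third point, \eqref{eq:same} holds, after a change of sign, for any two samples at points of $\cC$ within $\delta^8$ of each other. Now let $w,w'\in\cC$ be arbitrary. We have $\ip{w^*}{w'^*}=X_0+yz'+y'z$, where $X_0$ is tame and is determined by the products with the $u_i^*$. The product of the last two terms is tame, so each of them is at most $e^{o(D)}\max(1,|\ip{w^*}{w'^*}|)$. Thus resampling, at the same points or at points within $\delta^8$, changes $\ip{w^*}{w'^*}^2$ by at most $\eta\max(1,|\ip{w^*}{w'^*}|^2)$. This gives a step function $F$ which satisfies (2), has the stated values, and satisfies (1) on $\cC$. Transfer gives (1) in general.
\end{proof}

If $\sigma$ were finite, then (2) and the ultrametric inequality would give $a^2\approx F(c_0)\approx F(1)\approx1$, which is false. So $\sigma$ is archimedean, and $\eta\to0$.

\begin{lem}\label{lem:square}
$F(c)\approx c^2$ for all $c\in[-1,1]$.
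\end{lem}

\begin{proof}
Let $S=\sup|F|$ and $N_2=(n+1)(n+2)/2$. On the sphere $S^{n-1}=\cS\cap o^\perp$ consider the kernel $K(w,w')=F(\ip w{w'})/S$. A matrix of squared inner products in dimension $n+1$ has rank at most $N_2$. So all minors of $K$ of size $N_2+1$ are $O(\eta)$. Here we use Lemma \ref{lem:F}(1), after moving the points slightly, by (2), to separate them.

Let $\mu_r$ be the supremum of the absolute values of the minors of size $r$. There is $1\le r\le N_2$ with $\mu_r>0$ and $\mu_{r+1}\le\eta\mu_r$, after decreasing $\kappa$. Choose a minor of size $r$ and absolute value at least $\mu_r/2$, with columns $w_1',\dots,w_r'$. Cramer's rule gives
\begin{equation}\label{eq:cramer}
K(w,w')=\sum_{j\le r}K(w,w_j')\,b_j(w')+O(\eta),\qquad|b_j|\le2.
\end{equation}
The operator with kernel $K$ is scalar on each space of spherical harmonics. The odd degrees contribute $O(\eta)$, because $\cP=-\cP$ makes $K$ even up to $O(\eta)$. In degree at least four these spaces have dimension greater than $N_2$, since $n\ge4$. As \eqref{eq:cramer} approximates $K$ by an operator of rank at most $N_2$, these degrees also contribute $O(\eta)$ to the Hilbert--Schmidt norm. So $K$ is within $O(\eta)$, in $L^2$, of an even quadratic polynomial in $\ip w{w'}$.

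Replace $(w,w')$ by $(kw,kw')$ in \eqref{eq:cramer} and average over $k\in\SO(n)$. This shows that $K(\cdot,w')$ is uniformly within $O(\eta)$ of an even quadratic polynomial. Averaging over the stabilizer of $w'$ gives
$$F(c)=\alpha+\beta c^2+O(\eta S)\ \text{ for all }c,\qquad\text{and so}\qquad\alpha+\beta=1+O(\eta S).$$

Let $\pi_w$ be the orthogonal projection to the line of $w$. Fix pairwise crossing $w_1,\dots,w_{N_2}\in\cS$ whose projections form a basis of the self-adjoint operators on $V$. A generic small perturbation of points of $S^{n-1}$ will do. The $N_2+1$ operators $\pi_{w_i^*}$ and $\mathrm{Id}$ are linearly dependent, so their Gram determinant for the trace form vanishes. Let $\mathsf G=(\ip{w_i}{w_j}^2)$, and note that $\mathbf 1^T\mathsf G^{-1}\mathbf 1=\tr(\mathrm{Id})=n+1$. We get
$$O(\eta S^{N_2})=\det\begin{pmatrix}\beta\mathsf G+\alpha\mathbf 1\mathbf 1^T&\mathbf 1\\ \mathbf 1^T&n+1\end{pmatrix}=(n+1)\det(\mathsf G)\,\beta^{N_2-1}\bigl(\beta+(n+1)\alpha-1\bigr).$$
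Thus $\alpha\beta^{N_2-1}=O(\eta S^{N_2})$. If $S\to\infty$, then $|\alpha|$ and $|\beta|$ are both comparable to $S$, which is impossible. So $S$ is bounded. Finally, $a^2-1\approx\beta(c_0^2-1)$ shows that $\beta$ is a unit. Hence $\alpha\approx0$ and $\beta\approx1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fast}]
It remains to remove the signs, as in Wigner's theorem. Fix bases $(w_i)$ and $(w_i')$ of $V$, lying in $\cS$, such that the $2n+2$ vectors are pairwise crossing and generic. Suppose that we change the signs of some off-diagonal entries of their Gram matrix, symmetrically, and that the rank stays at most $n+1$. Then the change comes from changing signs of vectors. Indeed, otherwise some triangle has an odd number of changes. Specialize its vertices to three vectors in a plane, and $n-1$ further vectors to an orthonormal basis of the complement in $V_\C$. This makes a minor of size $n+2$ non-zero, so that minor is non-zero generically.

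Let $g\in G$ have depth at most $t$, and let $y$ be close to the identity. Take samples $v_i$ and $v_i'$ from the translates by $g$ and $gy$ of fixed cells at $w_i$ and $w_i'$. By Lemmas \ref{lem:F} and \ref{lem:square} and Proposition \ref{prop:pairs}, their conjugates have the Gram matrix of $(w_i,yw_i')$, up to signs and $O(\eta)$. By the previous paragraph there is $\Theta\in\mathrm O(V_\C)$ with
$$\Theta^{-1}\sigma(v_i)=\pm w_i+O(\eta),\qquad\Theta^{-1}\sigma(v_i')=\pm yw_i'+O(\eta).$$
Either half of the samples determines $\Theta$, up to sign and a right factor $1+O(\eta)$. By keeping the $v_i'$ and resampling the $v_i$, we see that $\Theta$ is concentrated near a single value $\pm\Theta_g$. This value can be chosen $\Gamma$-equivariantly. Using the same $v_i'$ for the frames $g$ and $gy$ gives $\Theta_g^{-1}\Theta_{gy}=\pm y+O(\eta)$.
\end{proof}

\section{Places of slow growth}

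For a place $\sigma$ and $o\in\cO$, write $\|y\|_o=\|\iota_oy\|_\sigma^{d_\sigma}$, and use the same notation for operator norms. Let $\mathrm{len}(\gamma)$ be the distance from $o$ to $\gamma o$ inside the preimage of the core.

\begin{prop}\label{prop:slow}
Assume that $d\,h_0\ll R$. Let $\sigma$ be a place such that $\|\gamma\|_o\le e^{o(t)}$ for all $o\in\cO$ and all loops $\gamma$ at $o$ of length at most $t$. Then
$$\log\|\gamma\|_o\le CR+e^{-\kappa t}\,\mathrm{len}(\gamma)\qquad\text{for all }\gamma\in\Gamma,\ o\in\cO.$$
\end{prop}

By Lemma \ref{lem:coordinates} and \eqref{eq:liouville}, the norms $\|\cdot\|_o$ and $\|\cdot\|_{o'}$ agree up to a factor $e^{CR}$ when $\dist(o,o')\le R$. If $\sigma$ is finite and the residue field of $\Bbbk$ has more than $e^{C'R}$ elements, with $C'$ large, then they agree exactly and there is nothing to prove. Otherwise, the projective space over the completion of $E_o$ is covered by $(e^R/\varepsilon)^C$ balls of radius $\varepsilon$, for the metric defined by $\|\cdot\|_o$. Let $\mathsf W_o$ be the Wasserstein distance of this metric.

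For $x,y\in\Hy^n$ choose $v\in\cP$ with probability proportional to $\chi(\ip vx)\chi(\ip vy)$, and let $\nu_{x,y}$ be the law of the line of $\sigma(v)$. This is symmetric in $x,y$ and $\Gamma$-equivariant. By Proposition \ref{prop:equi}, $y\mapsto\nu_{o,y}$ is $O(1)$-Lipschitz in total variation on $B(o,2t)$.

\begin{lem}\label{lem:radon}
For $y$ at distance at least $t/10$ from $o$, let $y'\in[o,y]$ be at distance $t/10$ from $o$. All but $e^{(n-1-\kappa)t}$ points $y\in\cO\cap B(o,t+R)$ satisfy $\mathsf W_o(\nu_{o,y},\nu_{o,y'})\le e^{-\kappa t}$.
\end{lem}

\begin{proof}
Fix a subset $Z$ of projective space. Smooth the counting measure on $\{v:\sigma(v)\in Z\}$ at scale $e^{-\kappa T}$. By Proposition \ref{prop:equi}, up to an error $e^{-\kappa T}$ the number $\nu_{o,y}(Z)$ is the average of a bounded function on $\cS$, independent of $y$, against the weight $\chi(\ip wo)\chi(\ip wy)$. In polar coordinates at $o$ write $y=(\cosh\varrho,\,b\sinh\varrho)$ and $w=(\sinh r,\,u\cosh r)$, with $b,u\in S^{n-1}$. The weight confines $u$ to $u\cdot b=\tanh r+O(e^{-\varrho})$. So this is an average over $r$ of spherical means, centred at $b$, of bounded functions on $S^{n-1}$.

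The spherical mean of radius $\vartheta\in[\pi/4,3\pi/4]$ acts on harmonics of degree $j\ge1$ by a Gegenbauer multiplier. This multiplier is $O(1/j)$, and its derivative in $\vartheta$ is $O(j)$. So the spherical mean is $\frac12$-H\"older in $\vartheta$ as an operator on $L^2$. Therefore, on each sphere of radius $\varrho\in[t/10,2t]$,
$$\|\nu_{o,y}(Z)-\nu_{o,y'}(Z)\|_{L^2(db)}\ll e^{-t/20}.$$
Sum this over a partition of projective space into $e^{O(\kappa t)}$ sets of diameter $e^{-2\kappa t}$, with $\kappa$ small. Chebyshev's inequality bounds the volume of the set of bad $y$. By the Lipschitz property, each bad point is surrounded by a ball of radius $\gg e^{-\kappa t}$ of points at least half as bad. This gives the count.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slow}]
For one $o$ in each orbit, choose independent uniform $g_1,g_2\in\cG_{t/2}(o)$. Put $p(o)=g_1o$ and $q(o)=g_2o$, and extend $p$ and $q$ equivariantly to $\cO$. Let $\theta_o=\nu_{p(o),y}$, where $y\in[p(o),o]$ is at distance $t/10$ from $p(o)$. Define $\theta'_o$ in the same way from $q(o)$.

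Let $\dist(o,o')\le R$, and write $p=p(o)=g_1o$ and $q=q(o')$. Let $\kappa'$ be small compared with the exponent in Lemma \ref{lem:radon}. By \eqref{eq:spread}, $\dist(p,q)\ge(1-\kappa')t$ with probability at least $1-e^{-\kappa t}$. If $g_1^{-1}q$ equals a given point $y$, then $g_1^{-1}o\in B(o,t/2)\cap B(y,t/2+R)$, and $g_1$ determines $q$. For $\dist(o,y)\ge(1-\kappa')t$ this event has probability at most $e^{-(n-1)t+O(\kappa't)}$. So, with probability at least $1-e^{-\kappa t}$, the point $q$ is not exceptional in Lemma \ref{lem:radon} for the base point $p$, and the same holds with $p$ and $q$ exchanged. Moreover, $[p,q]$ is within $e^{-t/10}$ of $[p,o]$ and of $[q,o']$ at distance $t/10$ from its ends. Hence
$$\mathsf W_p(\nu_{p,q},\theta_o)\le e^{-\kappa t},\qquad\mathsf W_q(\nu_{p,q},\theta'_{o'})\le e^{-\kappa t}.$$
There are $e^{O(R)}$ orbits of pairs $(o,o')$, so we can arrange this for all of them at once. By hypothesis the norms at $p$, $q$ and $o$ agree up to $e^{o(t)}$. So $\theta_o$ is close to $\theta'_{o'}$, which in turn is close to $\theta_{o'}$. We have obtained
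\begin{equation}\label{eq:theta}
\theta_{\gamma o}=\sigma(\gamma)\theta_o,\qquad\mathsf W_o(\theta_o,\theta_{o'})\le e^{-\kappa t}\quad\text{if }\dist(o,o')\le R.
\end{equation}

We finish with a quantitative form of Furstenberg's lemma. Choose $10N_1$ words $b_j$ of bounded length in $\cG_R(o)$, any $N_1$ of which are linearly independent. By \eqref{eq:liouville}, their norms and the inverses of these determinants are at most $e^{CR}$. So, for any line $y$ and any hyperplane, fewer than $N_1$ of the lines $b_jy$ are within $e^{-CR}$ of the hyperplane. By \eqref{eq:theta} each $b_j$ almost preserves $\theta_o$. Thus, for some $C_1$, the measure $\theta_o$ gives mass at most $1/5$ to the $e^{-C_1R}$-neighbourhood of any hyperplane.

Suppose that the orthogonal matrix $\iota_o\iota_{o'}^{-1}$ has norm $S$, in the normalization of this section. It maps the complement of the $e^{-C_1R}$-neighbourhood of one hyperplane into the $O(e^{C_1R}/S)$-neighbourhood of another. So there is $C_2$ such that $\mathsf W_o(\theta_o,\theta_{o'})\le e^{-2C_1R}$ implies $S\le e^{C_2R}$.

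Now let $o_0,\dots,o_J\in\cO$ be a chain with steps at most $R$, and let $J\le e^{\kappa t/2}$ with $\kappa$ as in \eqref{eq:theta}. If the norms at $o_0,\dots,o_{j-1}$ agree with that at $o_0$ up to $e^{C_2R}$, then $\mathsf W_{o_0}(\theta_{o_0},\theta_{o_j})\le Je^{O(R)-\kappa t}$. So the same holds for $o_j$. By induction, the norms at the two ends of the chain agree up to $e^{C_2R}$. Cutting a path from $o$ to $\gamma o$ into such chains proves the proposition.
\end{proof}

\section{Proof of the main result}

We first record what it means for loops that $\sigma$ is $\eta$-standard, with $\eta=o(1)$. Let $\gamma$ be a loop of length at most $t$ at $o\in\cO$, and let $g$ be a frame at $o$. Write $g^{-1}\gamma g=y_1\cdots y_J$, with $J\ll1+|\gamma|$ small steps along $[o,\gamma o]$. Then
\begin{equation}\label{eq:product}
\Theta_g^{-1}\sigma(\gamma)\Theta_g=\pm(y_1+O(\eta))\cdots(y_J+O(\eta)).
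\end{equation}
If $|\gamma|\le C_0R$, it follows that $\sigma(\gamma)$ has spectral radius $e^{O(R)}$, and that $\sigma(\tr\gamma)=\pm\tr\gamma+O(\eta e^{O(R)})$.

\begin{lem}\label{lem:weil}
If $M$ is closed, then every $e^{-R}$-standard place is standard.
\end{lem}

\begin{proof}
For frames $g$ near a point $x\in\Hy^n$, the elements $\Theta_gg^{-1}$ of $\mathrm O(V_\C)/\pm1$ agree up to $O(e^{-R})$, in the left invariant metric attached to $x$. Take centres of mass with respect to a partition of unity on $M$. We get a smooth map $\Theta:\Hy^n\to\mathrm O(V_\C)/\pm1$ with $\Theta(\gamma x)=\sigma(\gamma)\Theta(x)\gamma^{-1}$. Then $\zeta=\Theta^{-1}\mathrm d\Theta$ is a $1$-form on $M$ with values in the complexified adjoint flat bundle. It satisfies $\mathrm d\zeta+\zeta\wedge\zeta=0$ and $\|\zeta\|_{H^l}\le e^{o(R)-R}$.

By the Bochner formula of Weil and Matsushima--Murakami (\cite{We}, \cite[Chapter VII]{Ra}), the Hodge Laplacian of this bundle is bounded below, on $0$-forms and on $1$-forms, by a positive constant depending only on $n$. So $\zeta=\mathrm d\xi+\zeta'$, where $\zeta'$ is coclosed and
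$$\|\xi\|_{H^{l+1}}\ll\|\zeta\|_{H^l},\qquad\|\zeta'\|_{H^l}\ll\|\mathrm d\zeta\|_{H^l}\le e^{o(R)}\|\zeta\|_{H^l}^2.$$
Here $e^{o(R)}$ bounds the Sobolev constants of $M$. Replacing $\Theta$ by $\Theta\exp(-\xi)$ replaces $\zeta$ by a form of $H^l$-norm at most $e^{o(R)}\|\zeta\|_{H^l}^2$. The iteration converges to an equivariant map with $\zeta=0$. This map is constant, so $\sigma(\gamma)=\pm\Theta\gamma\Theta^{-1}$ for all $\gamma\in\Gamma$.
\end{proof}

\begin{prop}\label{prop:degree}
We have $d\,h_0\ll R$, and hence $d\ll R$. If $M$ has a cusp, then $\Bbbk=\Q$.
\end{prop}

\begin{proof}
Let $\gamma_0$ be a loop of length at most $C_0R$ at some $o\in\cO$, with an eigenvalue $\lambda$ of height $h_0$. It is loxodromic, since the eigenvalues of parabolic elements of $\Gamma$ are roots of unity. Its axis is within $O(R)$ of $o$. Let $g_0=\gamma_0^k$ be the largest power with translation length at most $t/2$. Then $k\gg t/R$ and $|g_0|\le t$.

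Let $\Xi$ be the set of places where $D=\log\|g_0\|_\sigma$ exceeds $\omega(\sigma)$. Since $D\ge k\log^+|\lambda|_\sigma$, the places outside $\Xi$ contribute at most $k^{-1}\int\omega=o(h_0)$ to $h(\lambda)$. By Proposition \ref{prop:fast}, the places in $\Xi$ are archimedean and $o(1)$-standard. So $\log^+|\lambda|_\sigma\ll R$ on $\Xi$, and
$$h_0\ll R\cdot\mathrm{meas}(\Xi)\le R.$$

Suppose that $M$ is closed, and let $\sigma\in\Xi$. Apply \eqref{eq:product} to $g_0$, with frames along its axis. All but boundedly many factors are then $o(1)$-perturbations of one fixed $a_s$, and the others perturb rotations about the axis. An invariant cone shows that $\sigma(g_0)$ has spectral radius at least $e^{t/5}$. So $D\ge t/5$, and $\sigma$ is standard by Proposition \ref{prop:fast} and Lemma \ref{lem:weil}. Thus $\mathrm{meas}(\Xi)\le1/d$ and $d\,h_0\ll R$. By \eqref{eq:gap}, $d\ll R$.

Suppose now that $M$ has a cusp. It suffices to prove that $\Bbbk=\Q$. There is a unipotent loop $u\ne1$ of bounded length at some $o\in\cO$. Take $g_0=u^j$ with $j=\lfloor e^{t/3}\rfloor$, so that $|g_0|\le t$. We have $u^j+u^{-j}-2=j^2(u+u^{-1}-2)\ne0$, and $u$ has height $O(R)$. Also $\int\omega=o(t)$. So $D\ge t/2>\omega(\sigma)$ for a proportion $1-o(1)$ of the archimedean places, and these places are $e^{-\kappa t}$-standard.

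Let $z=(\tr\gamma)^2$, where $\gamma$ is any loop of length at most $C_0R$ at any point of $\cO$. Then $h(z)\ll R$, and a proportion $1-o(1)$ of the conjugates of $z$ lie within $e^{-\kappa t}$ of $z$. If $z$ had degree $r\ge2$, the discriminant of its minimal polynomial over $\mathbb Z$ would have absolute value at most $e^{r^2(O(R)-\kappa t)}<1$. Hence $z\in\Q$.

Let $\tau\in\mathrm{Gal}(\Qb/\Q)$, and let $\Gamma_o$ be generated by the loops of length at most $2R$ at $o$. The polynomial identity $(\tr\gamma)^2=(\tr\,\tau\gamma)^2$ holds on words of bounded length. By stabilization of spans it holds on $\Gamma_o$, since $C_0$ is large. So the Zariski closure of $\{(\gamma,\tau\gamma):\gamma\in\Gamma_o\}$ in the square of the simple group $\mathrm{PSO}(V_\C)$ is proper. By Goursat's lemma it is the graph of an automorphism. This automorphism preserves $\tr^2$, so it is conjugation by some $c_o\in\mathrm O(V_{\Qb})$, unique up to sign. For neighbouring $o,o'$ the group $\Gamma_o\cap\Gamma_{o'}$ is Zariski dense, so $\pm c_o$ does not depend on $o$. Finally $c_{\gamma o}=\pm\tau(\gamma)c_o\gamma^{-1}$ for all $\gamma\in\Gamma$. So $\tau$ fixes $\Bbbk$.
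\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\sigma$ be any place which is not standard. If $M$ has a cusp, then $\sigma$ is finite. By Proposition \ref{prop:degree}, we have $d_\sigma\omega(\sigma)=o(t)$ in Proposition \ref{prop:fast}, for every choice of $o$ and $g_0$. Suppose that $\|g_0\|_o\ge e^{\varepsilon t}$ for some loop of length at most $t$ and some fixed $\varepsilon>0$. Then $\sigma$ is archimedean and $e^{-R}$-standard. So $M$ is closed, and Lemma \ref{lem:weil} gives a contradiction. Therefore Proposition \ref{prop:slow} applies to $\sigma$.

Fix $o\in\cO$. The group $\Gamma$ has a finite symmetric generating set with $\mathrm{len}\le e^{o(R)}$. Let $\sigma$ be finite. By Proposition \ref{prop:slow}, applied to powers, the eigenvalues $\lambda$ of words of bounded length in this set satisfy $|\lambda|_\sigma^{d_\sigma}\le1+o(1)$. They have bounded degree over $\Bbbk$, so $|\lambda|_\sigma\le1$. At a finite place, the joint spectral radius of a set of matrices is attained by a word of length at most $(n+1)^2$ \cite[Lemma 2.1(a)]{Br}. Hence all eigenvalues of all elements of $\Gamma$ are algebraic integers.

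If $M$ has a cusp, the traces of $\mathrm{Ad}\,\Gamma$ are therefore rational integers. By Vinberg's theorem \cite{Vi}, $\mathrm{Ad}\,\Gamma$ is definable over $\mathbb Z$. So $\Gamma$ is arithmetic, a contradiction.

Suppose that $M$ is closed. At a non-standard archimedean place use the norm
$$y\mapsto\sup_{\gamma\in\Gamma}\|\sigma(\gamma)y\|_o\exp(-e^{-\kappa t}|\gamma|),$$
which is finite by Proposition \ref{prop:slow}. In this norm, every $\gamma$ with $|\gamma|\le e^{\kappa t/2}$ has operator norm $1+o(1)$.

Let $g\in\Gamma$ be a square, with translation length at least $R$ and $|g|\ll R$. An even power of a non-trivial element of $\cG_R(o)$ will do. Put
$$Q(y)=5+y+y^2+y^{-2},\qquad\hat g=Q(g)\,Q(g^{-1})^{-1}.$$
The function $Q$ has no zero on the unit circle or on the positive reals, and $Q(g^{-1})$ is the adjoint of $Q(g)$. So $\hat g\in G$. If $\mu\ge e^R$ is the top eigenvalue of $g$, then $\hat g$ translates the axis of $g$ by
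\begin{equation}\label{eq:tiny}
0<\log\bigl(Q(\mu)/Q(\mu^{-1})\bigr)\le e^{-R}.
\end{equation}
At each non-standard archimedean place, $Q(g^{\pm1})$ and their inverses have bounded norm.

We claim that $\hat g$ commensurates $\Gamma$. Let $o_i$ be representatives of $\Gamma\backslash\cO$ within $e^{o(R)}$ of $o$. For $y=\gamma o_i$ within $e^{\kappa t/3}$ of $o$, choose $\gamma'o_{i'}$ within distance one of $\hat gy$, and put $x=\gamma'^{-1}\hat g\gamma$. With the bases from the proof of Lemma \ref{lem:coordinates}, consider the numbers
$$z=\det(Q(g))^4\,\tr(xbx^{-1}b')^2,\qquad b\in\mathcal B_{o_i},\ b'\in\mathcal B_{o_{i'}}.$$
They lie in $\Bbbk$, because $g$ is a square. They are algebraic integers, by the Cayley--Hamilton theorem. They are bounded at the non-standard archimedean places. At the standard place they are at most $e^{O(R)}$, because $xo_i$ is within distance one of $o_{i'}$. An algebraic integer all of whose conjugates are smaller than one in absolute value is zero. So there are at most $e^{O(R)}C^d=e^{O(R)}$ integers of $\Bbbk$ with these bounds. Given $i$ and $i'$, the numbers $z$ determine $x$ up to boundedly many choices. Thus only $e^{O(R)}$ triples $(i,i',x)$ occur.

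Two points $y$ with the same triple are equivalent under $\Gamma'=\Gamma\cap\hat g^{-1}\Gamma\hat g$. So a ball of radius $e^{\kappa t/3}-1$ in the connected manifold $\Gamma'\backslash\Hy^n$ is covered by $e^{O(R)}$ unit balls. Since $R=o(t)$, this manifold is compact. This proves the claim.

Since $\Gamma$ is not arithmetic, its commensurator in $G$ is discrete, by the theorem of Margulis \cite[Chapter IX]{Ma}. Covolumes of lattices in $G$ are bounded below \cite{KM}, so $\Gamma$ has index $O(\vol M)$ in its commensurator. Hence $\hat g^j\in\Gamma$ for some $1\le j\le e^{o(R)}$. By \eqref{eq:tiny}, $M$ has a closed geodesic of length at most $e^{o(R)-R}$. But all closed geodesics of $M$ have length at least $e^{-o(R)}$. This contradiction proves the theorem.
\end{proof}

\end{document}
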